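# Bridgeland's conjecture for K3 surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every complex projective K3 surface, we prove that the stability conditions whose central charge spans a positive plane form a contractible space. This proves Bridgeland's conjecture on the group of derived autoequivalences, previously known in Picard rank one.

## 1. Introduction

Mirror symmetry predicts that the autoequivalences of the derived category of a Calabi–Yau variety are monodromies of its mirror family. For the resolved $A_n$-singularity the mirror is the conic bundle $uv=z^{-1}\prod(z-a_i)$ studied by Chan and Ueda [CU], and the monodromies come from braiding the $a_i$. For K3 surfaces the prediction is a conjecture of Bridgeland.

Let $X$ be a complex projective K3 surface, $\mathcal D=D^b(X)$, and $\Lambda=\mathbb Z\oplus NS(X)\oplus\mathbb Z$, with the Mukai pairing $(v(E),v(F))=-\chi(E,F)$. A *root* is a class of square $-2$. The pairing identifies central charges with vectors $Z=x+iy\in\Lambda_{\mathbb C}$.

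Let $\mathcal P$ be the set of $Z$ for which $x,y$ span a positive definite plane. Let $\mathcal P_0\subset\mathcal P$ be the complement of the hyperplanes orthogonal to roots, and $\mathcal P_0^+$ its component containing $e^{iH}$ for sufficiently ample $H$. Let $\operatorname{Stab}(X)$ be the space of numerical stability conditions with the support property.

Bridgeland [Br2, Theorem 1.1] constructed a connected component $\operatorname{Stab}^\dagger(X)$ that covers $\mathcal P_0^+$. Its deck group consists of the cohomologically trivial autoequivalences that preserve it. He conjectured that this component is simply connected and is preserved by all autoequivalences [Br2, Conjecture 1.2].

**Previous results.** Bayer and Bridgeland [BB] proved the conjecture, and contractibility, in Picard rank one. This is still the case recorded as known in [OY]. Analogues hold for generic twisted and generic non-projective K3 surfaces [HMS1], for the resolved $A_n$-singularity [IU, IUU], and for 2-Calabi–Yau categories of finite ADE type [Br3, BT, AMY].

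**Theorem 1.1.** *For every complex projective K3 surface $X$, the space*
$$\Sigma=\{\sigma\in\operatorname{Stab}(X): Z_\sigma\in\mathcal P\}$$
*is contractible.*

**Corollary 1.2.** *The component $\operatorname{Stab}^\dagger(X)$ is contractible and is preserved by $\operatorname{Aut}D^b(X)$. The space $\mathcal P_0^+$ is aspherical, and there is an exact sequence*
$$1\to\pi_1(\mathcal P_0^+)\to\operatorname{Aut}D^b(X)\to\operatorname{Aut}^+H^*(X,\mathbb Z)\to1,$$
*where $\operatorname{Aut}^+$ denotes the orientation-preserving Hodge isometries.*

*Proof.* The space $\Sigma$ is connected, contains $\operatorname{Stab}^\dagger(X)$, and is invariant under autoequivalences. Now apply Bridgeland's covering theorem. Surjectivity on the right is known [HLOY]. ∎

This also reproves the orientation theorem of [HMS2]. We make no claim about stability conditions with central charge outside $\mathcal P$.

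**Method.** As in [BB], we move stability conditions towards the geometric chamber. The difficulty is that the motion runs into places where an ADE configuration of spherical objects becomes massless (compare [BPPW]).

We complete $\Sigma$ there by *laminations*, which are weighted presilting objects. Sections 2–4 construct an intersection pairing and prove an analogue of smoothing the crossings of curves on a surface (Theorem 4.3). Sections 5–7 deduce that sublevel sets of masses are locally contractible and that the motion can be continued. Section 8 pushes any sphere in $\Sigma$ into a contractible set.

**Conventions.** Triangulated categories are $\mathbb C$-linear and dg enhanced. Fibres, fibre products and limits are homotopical. We put $\hom(E,F)=\sum_n\dim\operatorname{Hom}(E,F[n])$. The letter $C$ denotes varying constants.

We write $\mathcal D_\sigma(J)$ for the objects with phases in an interval $J$. The *factors* of $E$ are the stable factors of its Harder–Narasimhan (HN) factors, with multiplicity. We use the $\ell^1$ *mass*
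$$m_\sigma(E)=\sum_{\text{factors }A}|Z(A)|_1,\qquad |a+ib|_1=|a|+|b|.$$
It is the sum of $y$ over the cohomology objects for the heart $\mathcal D_\sigma(0,1]$ and of $x$ over those for $\mathcal D_\sigma(-\frac12,\frac12]$. Hence it is subadditive in triangles.

We use three standard facts [Br1, §§6–7; Br2, §9].

* **(S1)** A path of central charges lifts as long as the constant in the support property stays bounded.
* **(S2)** Fix $E$. For $\sigma$ near $\sigma_0$, the $\sigma$-factors of $E$ are $\sigma_0$-semistable, and their $\sigma_0$-factors together are those of $E$.
* **(S3)** Stability conditions with the same central charge and slicings at distance $<1$ are equal.

## 2. ADE categories

Fix a disjoint union of ADE diagrams, possibly empty. Let $A$ be its zigzag algebra, graded by path length, and put
$$\mathcal C=\operatorname{per}A\subset\mathcal T=D_{fd}(A),\qquad \mathcal S=\mathcal T/\mathcal C.$$
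We call $\mathcal C$ an *ADE category*. Let $S_i$ be the indecomposable projective modules and $P_i$ the simple modules placed in degree one. The $S_i$ are spherical, and $\operatorname{RHom}(S_j,P_i)=\mathbb C^{\delta_{ij}}[-1]$.

The space $V=K(\mathcal C)_{\mathbb R}$ has a positive definite Euler form $\langle\,,\rangle$, simple roots $[S_i]$ and fundamental weights $\omega_i$. Write $u\le u'$ if $u'-u$ is a nonnegative combination of simple roots. An object $M$ is *presilting* if $\operatorname{Hom}(M,M[>0])=0$, and *silting* if it also generates.

We use the following known results.

* **(A1)** The algebra $A$ is intrinsically formal. Koszul duality identifies $(\mathcal T,\mathcal C)$ with $(\operatorname{per}\Pi,D_{fd}\Pi)$ for the derived preprojective algebra $\Pi$. The category $\mathcal T$ is Hom-finite and $\bigoplus P_i$ is silting [EL, LU, LW, AMY].
* **(A2)** The basic silting objects of $\mathcal T$ are the $\bigoplus\beta P_i$, where $\beta$ is in the braid group generated by the twists in the $S_i$. They correspond, compatibly with the usual orders, to the bounded hearts $\langle\beta S_i\rangle$ of $\mathcal C$ [MY, Theorem 1.1; AMY]. Every presilting object is a summand of a silting object [AMY; AM, §2].
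* **(A3)** The $P_i$ remain indecomposable and pairwise non-isomorphic in $\mathcal S$, and every object of $\mathcal S$ is a sum of them [IY, Theorem 5.8].
* **(A4)** The space $\operatorname{Stab}(\mathcal C)$ is contractible and covers the complement of the root hyperplanes [Br3, BT, AMY].

For $M\in\mathcal T$, define $c(M)\in V$ by $\langle [S_j],c(M)\rangle=\chi(S_j,M)$. If $M\cong\bigoplus P_i^{n_i}$ in $\mathcal S$, put $w(M)=\sum n_i\omega_i$ and $t(M)=\sum n_i$.

An *arc* is an object $\beta P_i$. Twists act trivially on $\mathcal S$, so $w(\beta P_i)=\omega_i$, whereas $c(\beta P_i)=-\beta\omega_i$.

Write $R=\operatorname{RHom}_{\mathcal T}$ and $K=\operatorname{RHom}_{\mathcal S}$. The fibre of $R(M,M')\to K(M,M')$ is $M'\otimes^L_A\operatorname{RHom}_A(M,A)$. Since $A$ is graded symmetric, this gives a triangle
$$R(M',M)^*[-2]\to R(M,M')\to K(M,M') \tag{2.1}$$
whose first map is its own transpose. Thus $K(M,M')^*\simeq K(M',M)[1]$, naturally at the chain level. Under this duality, the images of $H^*R(M,M')$ and $H^*R(M',M)$ are each other's annihilators. This is Amiot's duality [Am]; see also [KL].

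Put
$$R^\flat(M,M')=\operatorname{fib}\Big(R(M,M')\to\bigoplus_{n\le0}H^nK(M,M')[-n]\Big),\qquad h=\dim H^*R^\flat .$$

**Lemma 2.1.**

(a) *The group $H^nR^\flat(M,M')$ is $\operatorname{Hom}(M,M'[n])$ for $n\ge2$, and $\operatorname{Hom}(M',M[2-n])^*$ for $n\le0$. Moreover $s/2\le h(M,M')\le s$, where*
$$s=\sum_{n\ge1}\big(\dim\operatorname{Hom}(M,M'[n])+\dim\operatorname{Hom}(M',M[n])\big).$$

(b) $-\chi(R^\flat(M,M'))=\langle w(M),w(M')\rangle-\langle c(M),c(M')\rangle$.

(c) *For a triangle $M_1\to M_2\to M_3$ in $\mathcal S$, put $d=w(M_1)+w(M_3)-w(M_2)$. Then $\langle d,w(M)\rangle$ is the rank of each of the connecting maps*
$$H^0K(M_1,M)\to H^1K(M_3,M),\qquad H^0K(M,M_3)\to H^1K(M,M_1).$$
*In particular $d$ is a sum of simple roots, and $d\neq0$ unless the triangle splits.*

*Proof.* The first assertion of (a) follows from (2.1). The same triangle shows that $h$ is $s$ minus the rank of $\operatorname{Hom}(M',M[1])^*\to\operatorname{Hom}(M,M'[1])$. This gives the bounds.

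For (b), write $\chi(R^\flat)$ as the finite sum
$$\sum_n(-1)^n\big(\dim H^nR-\mathbf 1_{n\le0}\dim H^nK\big).$$
Changing $M$ or $M'$ by a morphism with cone in $\mathcal C$ changes both sides of (b) equally. By (A3) we may therefore assume that both are sums of the $P_i$. Then both sides vanish.

For (c), lift the triangle to $\mathcal T$ and apply (b) to its three terms. By the long exact sequences, the alternating sums telescope to the stated rank. For the last assertions take $M=P_i$ and $M=M_1$. ∎

## 3. An intersection pairing

A *phased object* is an object $G\in\mathcal T$ together with a finite decreasing filtration of its image in $\mathcal S$. The filtration is indexed by real numbers, called phases, and has graded pieces $G_a\in\mathcal S$. We call $G$ a *probe* if its phases lie in $\frac12\mathbb Z$, and a *target* if they lie in $\frac14+\frac12\mathbb Z$.

Probes form the triangulated category $\mathcal T\times_{\mathcal S}\operatorname{Fil}(\mathcal S)$. It is Hom-finite and idempotent complete, hence Krull–Schmidt. The indecomposable summands of the $G_a$ are the *tails* of $G$, and $t(G)$ is their number. *Regrading* means applying $[k]$ and adding $k$ to all phases.

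A finitely filtered complex of vector spaces is *minimal* if its associated graded has zero differential. Every such complex is the sum of a minimal one, unique up to filtered isomorphism, and of complexes $\mathbb C\xrightarrow{\sim}\mathbb C$ lying in single filtration levels. An element of degree $n$ and level $s$ has *weight* $n+s$. Let $K^{>d}$ denote the subcomplex spanned by the elements of weight $>d$.

Let $G$ be a probe and $E$ a target. The complex $K=K(G,E)$ is filtered, with $K(G_a,E_b)$ in level $b-a$. Replace it by its minimal model. Put $E_{b,a}=E_b[k]$, where $k$ is the integer with $|b+k-a|=\frac14$. The classes in $H^nK(G_a,E_{b,a})$ then have weight $n\pm\frac14$. Define
$$R^\sharp(G,E)=R(G,E)\times_K K^{>1/2},$$
$$I(G,E)=\dim H^*R^\sharp(G,E)-\sum_{a,b}\langle w(G_a),w(E_{b,a})\rangle .$$
The cohomology is finite-dimensional by (2.1). If $G$ and $E$ have single phases differing by $\frac14$, then $R^\sharp=R^\flat$.

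The pairing $I$ is additive and invariant under regrading. We extend it bilinearly to formal positive combinations. Clearly
$$I(G,E)\ge-C\,t(G)\,t(E). \tag{3.1}$$

We will use the following observation.

$(*)$ *Using a non-minimal model of $K$ adds $r$ to $\dim H^*R^\sharp$, where $r$ is the rank of the graded differential from weights $\pm\frac14$ to weights $1\pm\frac14$. The extra classes have the latter weights.*

**Lemma 3.1.** *For a triangle of probes $G'\to G''\to G$, we have $I(G'',E)\le I(G',E)+I(G,E)$.*

*Proof.* Model $K(G'',E)$ by an extension of the other two minimal models. With this model, $R^\sharp(G'',E)$ is an extension of the other two complexes $R^\sharp$. By $(*)$,
$$\dim H^*R^\sharp(G'',E)+r\le\dim H^*R^\sharp(G',E)+\dim H^*R^\sharp(G,E).$$
By Lemma 2.1(c), $r=\sum_{a,b}\langle w(G'_a)+w(G_a)-w(G''_a),w(E_{b,a})\rangle$. ∎

**Lemma 3.2.** *Place the arc $P=\beta P_i$ at phase $a\in\frac12\mathbb Z$. Coarsen the filtration of a target $E$ by merging the phases $a+k\pm\frac14$ for each $k\in\mathbb Z$. Suppose that the coarse filtration comes from a filtration of $E$ in $\mathcal T$ with pieces $H_k[k]$, and that $\operatorname{Hom}(\beta S_j,H_k[n])=0$ for all $j,k$ and all $n\notin\{0,1,2\}$. Then*
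$$I(P,E)=-\sum_k\langle c(P),c(H_k)\rangle .$$

*Proof.* We may take $\beta=1$. Filtering by cohomological degree shows that $H_k$ is an extension of copies of $P_j[1]$, $P_j$ and $P_j[-1]$. By Lemma 2.1(a), $R^\flat(P,H_k)$ is concentrated in degree one.

The coarse filtration induces one on $R^\sharp(P,E)$. By $(*)$, its $k$th piece is $(R^\flat(P,H_k)\oplus\mathbb C^{r_k}[-1])[k]$. By Lemma 2.1(c),
$$r_k=\langle w(P),\,w(E_{a+k-1/4}[-k])+w(E_{a+k+1/4}[-k])-w(H_k)\rangle.$$
This piece lies in degree $1-k$. Differentials raise both the degree and $k$, so the spectral sequence degenerates. Lemma 2.1(b) now gives the formula. ∎

## 4. Resolving probes into laminations

A *lamination* is a pair $\lambda=(\lambda^0,\lambda^{1/2})$ of nonnegative combinations of arcs, placed at phases $0$ and $\frac12$, with the following property. The sums $U$ and $U'$ of the arcs occurring in $\lambda^0$ and $\lambda^{1/2}$ are presilting, and
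$$\operatorname{Hom}(U,U'[>0])=0=\operatorname{Hom}(U',U[>1]). \tag{4.1}$$

For a probe $G$ and $a\in\{0,\frac12\}$, put
$$w^a(G)=\sum_kw(G_{a+k}[-k]),\qquad \|G\|=\Big\langle\sum_i\omega_i,\ w^0(G)+w^{1/2}(G)\Big\rangle.$$
By Lemma 2.1(c), each $w^a$ is subadditive in triangles. The number $\|\cdot\|$ drops by at least one for each non-split direct summand of the associated graded triangle.

**Lemma 4.1.** *Let $G$ be a probe, and let $\eta_a\in\operatorname{Hom}_{\mathcal S}(G_a,G_a[1])$. Suppose that $\eta=(\eta_a)$ pairs to zero with $\operatorname{gr}f$ for every $f\in\operatorname{End}(G)$. Then $\eta$ is the associated graded of a morphism of probes $G\to G[1]$.*

*Proof.* Let $K=K(G,G)$, with its filtration $F$, and let $L\subset H^*K$ be the image of $H^*R(G,G)$. The endomorphism complex of the probe is $R\times_KF_{\ge0}$. So the image of $\operatorname{End}(G)$ in $H^0F_{\ge0}$ is the preimage of $L$.

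By naturality, duality identifies $(H^0F_{\ge0})^*$ with $H^1(K/F_{>0})$. Since $L^\perp=L$, the annihilator of that preimage is the image of $L^1$. Thus $\eta$ has the same image in $H^1(K/F_{>0})$ as some class in $H^1R$. The conclusion follows because $F_{\ge0}=K\times_{K/F_{>0}}\operatorname{gr}_0K$. ∎

**Lemma 4.2.**

(a) *If $G$ is an indecomposable probe with $t(G)\ge2$, there is a triangle $G\to G''\to G$ with $\|G''\|\le2\|G\|-t(G)$.*

(b) *Let $G,G'$ be non-isomorphic indecomposable probes with one tail each, the tails being isomorphic and of equal phase. There is an extension $G''$ of one by the other with $\|G''\|\le\|G\|+\|G'\|-1$.*

*Proof.* For a tail $M$, let $\eta_M:M\to M[1]$ be dual to the residue map $\operatorname{End}_{\mathcal S}(M)\to\mathbb C$.

(a) The algebra $\operatorname{End}(G)$ is local. Hence we can decompose the $G_a$ into tails so that it acts triangularly on all multiplicity spaces. Every diagonal entry of $\operatorname{gr}f$ then has the same residue as $f$.

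Choose nonzero scalars $s_M$, one for each tail, with sum zero. Lemma 4.1 applies to $\bigoplus s_M\eta_M$. The graded triangle of the resulting extension is a sum of $t(G)$ non-split triangles.

(b) If there were morphisms in both directions that are invertible on the tails, their composites would be units in local rings, and $G\cong G'$. So we may assume that no morphism $G'\to G$ is invertible on tails. Apply Lemma 4.1 to $G\oplus G'$, with $\eta_M$ going from the tail of $G$ to that of $G'$. The component $G\to G'[1]$ defines the extension. ∎

**Theorem 4.3.** *Let $G$ be a finite positive combination of probes, and let $\epsilon>0$. There is a lamination $\lambda$ with $w^a(\lambda)\le w^a(G)$ for $a=0,\frac12$, such that*
$$I(\lambda,E)\le I(G,E)+\epsilon\, t(E)\quad\text{for every target }E.$$

*Proof.* Consider all finite positive combinations $G'$ with $w^a(G')\le w^a(G)$ and $I(G',\cdot)\le I(G,\cdot)$. This set is closed under regrading terms and splitting direct sums. By Lemma 3.1 it is also closed under replacing $rH+rH'$ by $rH''$, for an extension $H''$ of $H$ by $H'$.

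Choose $G'=\sum r_HH$ in this set with $\|G'\|$ within $\delta$ of the infimum. Take the $H$ to be indecomposable and distinct up to regrading. No sequence of the above moves can lower $\|G'\|$ by more than $\delta$.

By Lemma 4.2(a), the terms with at least two tails satisfy $\sum r_Ht(H)\le2\delta$.

Regrade the terms with one tail so that the tail is some $P_i$ at a phase $a\in\{0,\frac12\}$. For fixed $(i,a)$, let their coefficients be $r_1\ge r_2\ge\cdots$. Distinct terms can be paired off in total amount at least $\frac12(r_2+r_3+\cdots)$. So Lemma 4.2(b) gives $r_2+r_3+\cdots\le2\delta$.

For each $(i,a)$, keep only the largest term, and keep it only if $r_1>4\delta$. Discard everything else and call the result $\lambda$. The discarded terms satisfy $\sum r_Ht(H)\le C\delta$. By (3.1), $\lambda$ satisfies the required inequalities when $\delta$ is small.

It remains to show that $\lambda$ is a lamination. Let $H_1,H_2$ be retained terms, possibly equal, with phases $a_1,a_2$. We claim that
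$$\operatorname{Hom}_{\mathcal T}(H_1,H_2[k])=0\quad\text{if }a_2+k-1\ge a_1 . \tag{4.2}$$
Let $H_2'$ be $H_2$ regraded by $k-1$. Any morphism $f$ as in (4.2) respects the filtrations, so it defines a triangle of probes $H_2'\to H''\to H_1$. In $G'$, replace $rH_1+rH_2$ by $rH''$, where $r=\frac14\min(r_{H_1},r_{H_2})>\delta$. At least $r$ of each of $H_1$ and $H_2$ remains.

Each of the following would lower $\|G'\|$ by at least $r$, and so cannot happen:

* The graded triangle does not split.
* The two tails of $H''$ lie in one indecomposable summand. Here we use Lemma 4.2(a).
* The summand of $H''$ carrying the tail of $H_1$, or that of $H_2'$, is not isomorphic to $H_1$, or to $H_2'$ respectively. Here we use Lemma 4.2(b) and the remaining amounts of $H_1,H_2$.

Hence $H_1\oplus H_2'$ is a summand of $H''$. Comparing dimensions of $\operatorname{Hom}_{\mathcal T}(H_1,-)$ shows that $f=0$. This proves (4.2).

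So each retained term is presilting in $\mathcal T$. It has one tail, and is therefore an arc by (A2). Finally, (4.2) says exactly that $U$ and $U'$ are presilting and satisfy (4.1). ∎

## 5. Charts

In this section $\mathcal D$ is either $D^b(X)$ or an ADE category. In the second case, put $\Lambda=K(\mathcal D)$, $(\,,)=-\chi$, $\mathcal P=\Lambda_{\mathbb C}$ and $\Sigma=\operatorname{Stab}(\mathcal D)$.

Fix $p\in\mathcal P$. Use the Euclidean norm obtained from $(\,,)$ by reversing its sign on the orthogonal complement of the plane of $p$. In the ADE case, reverse the sign everywhere.

Stable objects have nonzero classes $v$ with $v^2\ge-2$. Call such a class, or a stable object of that class, *small* if $p(v)=0$ and *big* otherwise. Only finitely many of these classes have $|p(v)|\le1$. The small ones are roots, and there is $c_p>0$ with
$$|p(v)|\ge c_p|v|\quad\text{for all big }v. \tag{5.1}$$

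A *chart at $p$* is a connected component $Y$ of $\{\sigma\in\Sigma:|Z_\sigma-p|<r\}$.

**Lemma 5.1.** *Let $0<\varepsilon<1/100$. If $r$ is small enough, every chart $Y$ at $p$ has the following properties.*

(a) *The objects with only small factors form a thick subcategory $\mathcal C$, independent of $\sigma\in Y$. It is an ADE category, and $V=K(\mathcal C)_{\mathbb R}$ embeds in $\Lambda_{\mathbb R}$. Let $\tau=\sigma|_{\mathcal C}$, and let $z$ be the projection of $Z_\sigma$ to $V^\perp_{\mathbb C}$. Then $\sigma\mapsto(\tau,z)$ identifies $Y$ with the contractible space*
$$\{(\tau,z)\in\operatorname{Stab}(\mathcal C)\times V^\perp_{\mathbb C}:|Z_\tau|^2+|z-p|^2<r^2\}.$$

(b) *For $E\notin\mathcal C$, let $\psi^\pm_\sigma(E)$ be the largest and smallest phases of its big factors. If $\sigma,\sigma'\in Y$ and $E\cong E'$ in $\mathcal D/\mathcal C$, then $|\psi^\pm_\sigma(E)-\psi^\pm_{\sigma'}(E')|<\varepsilon$. If $\psi^-_\sigma(G)\ge\psi^+_{\sigma'}(E)+\varepsilon$, then $\operatorname{Hom}_{\mathcal D/\mathcal C}(G,E)=0$.*

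(c) *Regard objects of $\mathcal D$ as objects of $\mathcal T$ through $\operatorname{RHom}(\bigoplus S_i,-)$. Every big stable object $E$ satisfies $t(E)\le C|p(E)|$, where $C$ depends only on $p$.*

*Proof.* (a) By (S2), having only small factors is an open and closed condition on $\sigma\in Y$. Let $V$ be the span of the classes of objects of $\mathcal C$, and write $Z_\sigma=z+u$ with $u\in V_{\mathbb C}$.

Along the segment from $Z_\sigma$ to $p$, charges of classes in $V$ are only rescaled. So the small stable objects do not change, and the half-open segment lifts by (5.1) and (S1). The objects of $\mathcal C$ are exactly those whose mass tends to zero along it. Hence $\mathcal C$ is thick.

The heart $\mathcal C\cap\mathcal D_\sigma(0,1]$ has finitely many stable classes, so it has finite length. Its simple objects are spherical. Their classes lie in an open half-space of a negative definite space and have nonnegative mutual pairings. They therefore form an ADE system of simple roots. By Serre duality their Ext algebra is the zigzag algebra, so $\mathcal C$ is an ADE category by (A1).

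The map $\sigma\mapsto(\tau,z)$ is a local homeomorphism. By (5.1) and (S1) it is a covering of the displayed space, which is contractible by (A4). So it is a homeomorphism.

(b) By (S2) and (5.1), the variation of $\psi^\pm_\sigma(E)$ along a path is at most $C/c_p$ times the length of the path of central charges. Any two points of $Y$ are joined by a path of length at most $3r$: move radially almost to $p$, change $\tau$ there, and move out again. This proves the estimate for $E=E'$, with a bound $O(r)$.

Now suppose $E\to E'$ has cone $B\in\mathcal C$. Choose $\sigma$ by lowering all phases of $\tau$ by a large even integer. Since $\operatorname{Hom}(S_i[j],E\oplus E')=0$ for $j\gg0$, the top HN factors of $E$ and $E'$ then have no small stable subobject. So $\phi^+=\psi^+$ for both objects. Also $\phi^+(B)\ll0$, and hence $\psi^+_\sigma(E)=\psi^+_\sigma(E')$. The same argument applies to a roof, and the dual argument applies to $\psi^-$.

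For the last assertion, represent a morphism by $G\to E'$, where $E'\cong E$ in $\mathcal D/\mathcal C$. Truncate $G$ to phases $\ge\psi_\sigma^-(G)$ and $E'$ to phases $\le\psi^+_\sigma(E')$. This changes nothing in $\mathcal D/\mathcal C$, and the morphism becomes zero.

(c) Measure phases so that $E$ has phase $\frac12$. Choose $\sigma'\in Y$ for which a whole heart of $\mathcal C$ has phase $\frac14$. By (b), $E$ is isomorphic in $\mathcal D/\mathcal C$ to an object $F\in\mathcal D_{\sigma'}(\frac38,\frac58)$.

Suppose $S\to F$ is nonzero, where $S$ is simple in that heart. Its image in $\mathcal D_{\sigma'}(0,1]$ has phases in $[\frac14,\frac58)$ and imaginary charge at most that of $S$. Thus the image has no big factor, and equals $S$. The quotient $F/S$ has no small factor, so by (b) it again lies in $\mathcal D_{\sigma'}(\frac38,\frac58)$.

Each such quotient lowers the imaginary charge by a definite amount. After finitely many steps, $\operatorname{Hom}(S,F)=0=\operatorname{Hom}(F,S)$ for all simples $S$. Then $\operatorname{RHom}(S,F)$ lies in degree one. So $F$ is a sum of arcs in $\mathcal T$, and $t(E)=\sum_S(v(S),v(F))$. The factors of $F$ are big and nearly aligned. Hence (5.1) gives $|v(F)|\le C|p(F)|=C|p(E)|$. ∎

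## 6. Convex sets of laminations are contractible

Fix an ADE category $\mathcal C$. Its laminations form a simplicial cone complex $\mathcal L$, which we give the weak topology. Define
$$Z_\lambda=-\langle c(\lambda^0),\cdot\rangle-i\langle c(\lambda^{1/2}),\cdot\rangle,\qquad w(\lambda)=(w^0(\lambda),w^{1/2}(\lambda)).$$
Then $|Z_\lambda|=|w(\lambda)|$. Let $\mathcal L^\circ\subset\mathcal L$ be the set where $Z_\lambda$ vanishes on no root.

**Lemma 6.1.** *The supports $U,U'$ of a lamination extend to silting objects $T,T'$ with $T'\in\operatorname{add}T*\operatorname{add}T[1]$.*

*Proof.* Take a triangle $U_1\to M\to U'\to U_1[1]$ whose last map is a left $\operatorname{add}U[1]$-approximation. By (4.1), the groups $\operatorname{Hom}(U,M[n])$, $\operatorname{Hom}(M,U[n])$ and $\operatorname{Hom}(M,U'[n])$ vanish for $n>0$. So $U\oplus M$ is presilting, and it extends to a silting object $T$.

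Now $U'\in\operatorname{add}T*\operatorname{add}T[1]$. By Bongartz completion [IJY], a two-term presilting object extends to a two-term silting object. ∎

For $\tau\in\operatorname{Stab}(\mathcal C)$, write $\mathcal C_\tau(0,1]=\langle\beta S_i\rangle$ and put $\lambda^{1/2}=\sum y(\beta S_i)\,\beta P_i$. Define $\lambda^0$ in the same way from $x$ and $\mathcal C_\tau(-\frac12,\frac12]$. This gives a lamination $\ell(\tau)$ with central charge $Z_\tau$.

If $\lambda^a_P$ is the coefficient of $P$ in $\lambda^a$, then for all $E\in\mathcal C$,
$$\sum_P\lambda^a_P\dim\operatorname{Hom}(P,E[1])=\sum_{\substack{\text{factors }B\text{ of }E\\ |\phi(B)-a|<1/2}}\operatorname{Re}\big(e^{-i\pi a}Z(B)\big). \tag{6.1}$$
Testing on shifts of simple objects shows that (6.1) characterizes $\ell(\tau)$.

**Lemma 6.2.** *The map $\ell$ is a homeomorphism onto $\mathcal L^\circ$. For every open $\mathcal O\subset\mathcal L\times\mathbb R^d$, the inclusion $\mathcal O\cap(\mathcal L^\circ\times\mathbb R^d)\to\mathcal O$ is a weak homotopy equivalence.*

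*Proof.* The real hyperplanes $x(\alpha)=0$ and $y(\alpha)=0$, for roots $\alpha$, divide $\operatorname{Stab}(\mathcal C)$ into a locally finite family of cells. On each cell both hearts are constant and $\ell$ is linear. The right side of (6.1) is continuous in $\tau$, so $\ell$ is continuous.

Fix $\lambda\in\mathcal L$ and a small ball $B$ about $p=Z_\lambda$. As $\tau$ moves radially towards $p$ in a chart over $B$, the lamination $\ell(\tau)$ converges. The limit is locally constant in $\tau$, so it depends only on the chart. We claim that exactly one chart has limit $\lambda$.

For existence, take $T,T'$ as in Lemma 6.1. The heart of $T'$ is a tilt of that of $T$. Any strictly positive weights on their arcs define a stability condition with these two hearts. Such laminations fill an open cone with $\lambda$ in its closure.

For uniqueness, let $Y,Y'$ both have limit $\lambda$. By (6.1), the same objects become massless in both. By Lemma 5.1(a), we can choose $\tau\in Y$ and $\tau'\in Y'$ with the same central charge and the same restriction to the massless subcategory.

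Let $E$ be big and $\tau$-stable of phase $\phi$. Near the end of the radial path in $Y'$, a big factor of $E$ of phase $\psi$ contributes a definite amount to a sum as in (6.1), centred at some $a\in\frac12\mathbb Z$ with $|a-\psi|\le\frac14$. This sum has the same limit in $Y$. By Lemma 5.1(b), $|a-\phi|<\frac12+\varepsilon$. So all big $\tau'$-factors of $E$ have phases within $\frac34+2\varepsilon$ of $\phi$.

An extreme $\tau'$-HN factor of $E$ outside this range would have only small factors. It would then be $\tau$-semistable of the same phase, contradicting the stability of $E$. So the slicings are at distance $<1$, and $\tau=\tau'$ by (S3). This proves the claim.

For $\lambda\in\mathcal L^\circ$, the claim shows that $\ell$ is bijective. In general, it shows that $\ell$ maps the chart with limit $\lambda$ onto the open set
$$\mathcal L^\circ\cap\operatorname{Star}(\lambda)\cap Z^{-1}(B).$$
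Hence $\ell$ is a homeomorphism, and these sets are contractible.

Each point of $\mathcal O$ has a basis of star-shaped open neighbourhoods. Shrinking compact subsets towards the centre shows that their intersections with $\mathcal L^\circ\times\mathbb R^d$ are weakly contractible. A map that is a weak equivalence over every member of a basis is a weak equivalence [Mc, Theorem 6]. ∎

Call a finite-valued function on $\mathcal L\times\mathbb R^d$ *convex* if it has the form
$$f(\lambda,z)=b|w(\lambda)|^2+\sup_j\big(g_j(z)+I(\lambda,E_j)\big).$$
Here $b\ge0$, the $E_j$ are positive combinations of targets with $t(E_j)$ bounded, and the $g_j$ are convex functions that are uniformly bounded on bounded sets. Such an $f$ is locally Lipschitz on each closed cone, so it is continuous.

Measure distance using the $\ell^1$ distance of arc coefficients plus $|z-z'|$. Convex functions have two useful properties.

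* **(C1)** Given finitely many convex $f$, points $q,q'$, and numbers $s\in[0,1]$, $\epsilon>0$, some point $q''$ satisfies $f(q'')\le(1-s)f(q)+sf(q')+\epsilon$ for all of them.

Indeed, interpolate $z$ linearly and apply Theorem 4.3. The quadratic term is controlled because $u\le u'$ implies $|u|\le|u'|$ for dominant weights.

* **(C2)** Two maps from a sphere to a fixed bounded set, at distance at most $\epsilon$, are joined by a homotopy along which $f$ exceeds its maximum on the two maps by at most $C_f\epsilon$.

Indeed, lower both laminations linearly to their coefficientwise minimum, and then interpolate $z$. The estimate follows from (3.1).

**Theorem 6.3.** *If $f_1,\dots,f_n$ are convex, then $\mathcal O=\{f_1<0,\dots,f_n<0\}$ is empty or weakly contractible.*

*Proof.* We first construct a substitute for squared distance. For an arc $P$ at phase $a$, let $\widehat P$ be the average of the two targets obtained by placing $P$ at the phases $a\pm\frac14$. Extend this linearly. For $q=(\mu,\zeta)$ define the convex function
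$$D_q(\lambda,z)=|w(\lambda)|^2+2I(\lambda,\widehat\mu)+|w(\mu)|^2+|z-\zeta|^2 .$$

For arcs at the same phase, $I(P',\widehat P)=h(P',P)-\langle w(P'),w(P)\rangle$. For arcs at different phases, $I(P',\widehat P)$ is the average of this expression for $P$ and for one of $P[\pm1]$. That average is nonnegative by Lemma 2.1(b). If both arcs belong to one lamination, it is zero by Lemmas 3.2 and 6.1. Thus $D_q(q)=0$, and
$$D_q(\lambda,z)\ge|w(\lambda)-w(\mu)|^2+|z-\zeta|^2+2\sum_{a,P,P'}\lambda^a_{P'}\mu^a_P\,h(P',P).$$

Distinct arcs with the same $w$ cannot be summands of one silting object. So they have $h\ge1$, by Lemma 2.1(a). Consequently
$$\operatorname{dist}(q,q')\le C\sqrt{D_q(q')}. \tag{6.2}$$
Lemma 2.1(a) also gives $h(M,M')\le2h(M',M)$. Hence, for fixed $q_*$, a bound on $D_{q_*}(q)$ gives a bound on $D_q(q_*)$.

We now prove by induction on $k\ge0$ that all nonempty sets of the stated form are $k$-connected. Take $\varphi:S^k\to\mathcal O$ and $q_*\in\mathcal O$. Choose $\gamma>0$ with $f_j<-\gamma$ on $\varphi(S^k)\cup\{q_*\}$, and choose $M$ with $D_{q_*}\circ\varphi<M$.

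Fix a small $s>0$. Triangulate $S^k$, and choose $q_\Theta\in\varphi(\Theta)$ for each top simplex $\Theta$. The image of $\varphi$ lies in a finite subcomplex, where $D_q(q')$ is jointly continuous. So for a fine triangulation, $D_{q_\Theta}<s$ on $\varphi(\Theta)$.

For each simplex $\Delta$ put
$$\mathcal O_\Delta=\{f_j<-\gamma\ \forall j,\quad D_{q_*}<(1-s)M,\quad D_{q_\Theta}<C_1s\ \ \forall\,\Theta\supset\Delta\}.$$
These sets increase with $\Delta$. Apply (C1) to $\varphi(u)$ and $q_*$ for each vertex $u$. This shows that they are nonempty, for a constant $C_1$ depending only on $q_*$ and an upper bound for $M$. By induction they are $(k-1)$-connected. So there is a map $\varphi'$ with $\varphi'(\Delta)\subset\mathcal O_\Delta$ for all $\Delta$.

By (6.2), $\varphi'$ is within $C\sqrt s$ of $\varphi$. For small $s$, the two maps are homotopic in $\mathcal O$ by (C2). Repeat the construction with the same $s$. Then $D_{q_*}$ tends uniformly to zero. By (6.2) and (C2), the map eventually becomes homotopic in $\mathcal O$ to the constant $q_*$. ∎

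## 7. Mass in a chart

Return to $\mathcal D=D^b(X)$, and fix a chart $Y$ at $p$ as in Lemma 5.1. Lemma 6.2 identifies $Y$ with a subset of $\mathcal L^\circ\times V^\perp_{\mathbb C}$.

Write $v^\perp$ for the projection of $v$ to $V^\perp$. The projection of $v(E)$ to $V$ is $c(E)$. Thus
$$(v(G),v(E))=(v(G)^\perp,v(E)^\perp)-\langle c(G),c(E)\rangle .$$

For $E\in\mathcal D$ and $\sigma\in Y$, let $E_b$ be the part of $E$ with phases in $(b-\frac14,b+\frac14]$, where $b\in\frac14+\frac12\mathbb Z$. This filtration defines a target $E_\sigma$. It also defines the linear function
$$\xi_\sigma(Z)=\sum_b\sqrt2\operatorname{Re}\big(e^{-i\pi b}Z(E_b)\big),$$
which satisfies $\xi_\sigma(Z_\sigma)=m_\sigma(E)$.

**Proposition 7.1.** *The function*
$$(\lambda,z)\mapsto\sup_{\sigma\in Y}\big(\xi_\sigma(z)+I(\lambda,E_\sigma)\big)$$
*is convex in the sense of §6. On $Y$ it equals the mass of $E$.*

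*Proof.* We claim that for $\sigma'=(\tau',z')\in Y$,
$$\xi_\sigma(z')+I(\ell(\tau'),E_\sigma)\le m_{\sigma'}(E), \tag{7.1}$$
with equality when $\sigma=\sigma'$. The equality follows from Lemma 3.2. Each side is the sum of an $x$-part and a $y$-part. We prove the inequality for the $y$-parts, the other case being identical.

Choose $\sigma''\in Y$ for which the whole heart $\mathcal C_{\tau'}(0,1]$ has phase $\frac12$. For each integer $k$, start with the $\sigma$-truncation triangle $E_{>k}\to E\to E_{\le k}$. Truncate its first term to $\sigma''$-phases $>k-\frac14$, and then truncate the new cone to $\sigma''$-phases $<k+\frac14$. By Lemma 5.1(b) this changes nothing in $\mathcal D/\mathcal C$. We obtain triangles
$$A_k\to E\to B_k,\qquad A_k\in\mathcal D_{\sigma''}(>k-\tfrac14),\quad B_k\in\mathcal D_{\sigma''}(<k+\tfrac14).$$

We have $\operatorname{Hom}^{\le0}(A_{k+1},B_k)=0$ both in $\mathcal D$ and in $\mathcal D/\mathcal C$. So the $A_k$ form a filtration of $E$ that agrees in $\mathcal D/\mathcal C$ with the original one. Its pieces $H_k[k]$ satisfy $H_k\in\mathcal D_{\sigma''}(-\frac14,\frac54)$. By Serre duality, Lemma 3.2 applies. Writing $y'=\operatorname{Im}Z_{\sigma'}$, the $y$-part of the left side of (7.1) is therefore
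$$\sum_ky'(H_k)=\sum_k(-1)^k\big(y'(A_k)-y'(A_{k+1})\big).$$

The big $\sigma'$-factors of $B_k$ have phases $\le k+\varepsilon$. Objects of $\mathcal C_{\tau'}(>k)$ have $\sigma''$-phases $\ge k+\frac12$, so they do not map to $B_k$. Hence $B_k\in\mathcal D_{\sigma'}(\le k+\varepsilon)$. Dually, $A_k\in\mathcal D_{\sigma'}(\ge k-\varepsilon)$.

Let $A'_k$ be the $\sigma'$-truncation $E_{>k}$. By the long exact cohomology sequence, $A_k$ and $A_k'$ have the same cohomology in phases $>k+1$. In phases $(k,k+1]$, the cohomology of $A_k$ is a subobject of that of $A'_k$. Its only other cohomology lies in phases $(k-1,k]$. Thus $(-1)^ky'(A_k)\le(-1)^ky'(A'_k)$. Summing over $k$ proves (7.1).

It remains to check boundedness. Let $b_\sigma$ be the sum of $|p(A)|$ over the big $\sigma$-factors $A$ of $E$. By (5.1), Lemma 5.1(c) and Lemma 2.1(c),
$$t(E_\sigma)\le Cb_\sigma,\qquad|\xi_\sigma(z)|\le Cb_\sigma|z|,\qquad\xi_\sigma(p)\ge b_\sigma/2 .$$
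Apply (7.1) and (3.1) at one fixed point $(\tau',p)$ with $Z_{\tau'}$ very small. This bounds $b_\sigma$ independently of $\sigma$. By (7.1), (3.1) and Lemma 6.1, $I(P,E_\sigma)$ is then bounded for each arc $P$. So the supremum is finite. ∎

Over $\mathcal P_0$ we have $\mathcal C=0$. There the proposition says that mass is convex along straight segments of central charges.

The next result extends the familiar fact that the $\operatorname{Ext}^1$ terms survive in the hyperext spectral sequence on a surface, used for example in [IU].

**Proposition 7.2.** *Let $G,E\in\mathcal D$ have finite filtrations indexed by $\frac12\mathbb Z$ and $\frac14+\frac12\mathbb Z$ respectively. Suppose that, for all $a,b$, there are no morphisms of negative degree in $\mathcal D/\mathcal C$ between $G_a$ and $E_{b,a}$, in either direction. Then*
$$I(G,E)+\sum_{a,b}\big(v(G_a)^\perp,v(E_{b,a})^\perp\big)\le\hom(G,E).$$

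*Proof.* Write $R_{\mathcal D}$ and $Q$ for RHom in $\mathcal D$ and in $\mathcal D/\mathcal C$. Let $S$ range over the objects of $\mathcal C$ with a map to $G$. The map
$$R_{\mathcal D}(G,E)\to R(G,E)=\lim_S R_{\mathcal D}(S,E)$$
is Serre dual to $\operatorname{colim}_S R_{\mathcal D}(E,S[2])\to R_{\mathcal D}(E,G[2])$. So its fibre is $Q(E,G)^*[-2]$.

In particular, this map is an isomorphism for $E\in\mathcal C$. Hence the fibres of $R_{\mathcal D}\to Q$ and $R\to K$ agree. We obtain
$$R_{\mathcal D}=R\times_KQ,\qquad \operatorname{fib}\big(Q(G,E)\to K(G,E)\big)=Q(E,G)^*[-2]. \tag{7.2}$$

Take minimal filtered models of $Q=Q(G,E)$, of $K$, and of $J=\operatorname{fib}(Q^{>1/2}\to K^{>1/2})$. By hypothesis, $Q/Q^{>1/2}$ lies in weights $\pm\frac14$. Call its dimension $q$. Applying (7.2) to the graded pieces shows that $J$ lies in weights $1\pm\frac14$ and $2\pm\frac14$. Call the respective dimensions $j_1$ and $j_2$.

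The complex $R'=R\times_KQ^{>1/2}$ is the fibre of $R^\sharp\to K^{>1/2}\to J[1]$. The second map raises weights by at least one, so it lands in $J^{>3/2}$. So does the differential of $J$. Hence $R'/J^{>3/2}$ is the direct sum of $R^\sharp$ and a $j_1$-dimensional complex with zero differential. The cone of $R'\to R_{\mathcal D}$ is $Q/Q^{>1/2}$. Therefore
$$\hom(G,E)\ge\dim H^*R^\sharp+j_1-j_2-q .$$

Now take Euler characteristics of the same triangles for each pair $(G_a,E_{b,a})$, and use Lemma 2.1(b). This gives
$$j_1-j_2-q=\sum_{a,b}\Big[\big(v(G_a)^\perp,v(E_{b,a})^\perp\big)-\langle w(G_a),w(E_{b,a})\rangle\Big].$$
The proposition follows. ∎

We extend mass linearly, and $\hom$ bilinearly, to positive combinations of objects.

**Corollary 7.3.** *Fix $0<\eta<\frac14$ and $M>0$. Let $Y$ be a chart at $p$ whose radius $r$ is sufficiently small in terms of $p$ and $\eta$. There is a constant $C$, depending only on $p$ and $M$, with the following property.*

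*Let $G$ be a positive combination of objects, and let $\sigma=(\tau,z)\in Y$ satisfy $m_\sigma(G)\le M$. Let $u_i$ be the classes of the factors of $G$, with coefficients $r_i$. There is a vector*
$$W=\sum r_ie_iu_i\in\Lambda_{\mathbb C},\qquad e_i=\frac{Z_\sigma(u_i)}{|Z_\sigma(u_i)|_1}+O(\eta),\qquad |W^\perp|\le C,$$
*such that, whenever $\delta>0$ and $|Z_\sigma-p|+C\delta<r$, some $\sigma'=(\tau',z+\delta W^\perp)\in Y$ satisfies*
$$m_{\sigma'}(G)\le m_\sigma(G)+\delta\hom(G,G)+\delta^2 .$$

*Proof.* For $\theta\in[\eta,1-\eta]$, round the phase of each factor as follows. If $|x|/(|x|+|y|)>\theta$, round to the nearest integer. Otherwise round to the nearest element of $\frac12+\mathbb Z$. This rule is monotone in the phase, so it coarsens the HN filtration and defines probes $G^\theta$.

Let $\mathbf G$ and $W$ be the averages over $\theta$ of $G^\theta$ and of $\sum_ae^{i\pi a}v(G^\theta_a)$. Then $W$ has the stated form. By (5.1) and Lemma 5.1(c), both $|W^\perp|$ and $t(\mathbf G)$ are bounded.

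The phases of $G^\theta_a$ differ from $a$ by at most $\frac12-\eta'$, where $\eta'>0$ depends only on $\eta$. Take $\varepsilon<\eta'$ in Lemma 5.1. Then Proposition 7.2 applies to $G^\theta$ and $G_{\sigma''}$ for every $\sigma''\in Y$. It gives
$$\xi_{\sigma''}(W^\perp)+I(\mathbf G,G_{\sigma''})\le\hom(G,G).$$

Apply Theorem 4.3 to $\ell(\tau)+\delta\mathbf G$. We obtain a lamination $\lambda$ with $|Z_\lambda|\le|Z_\tau|+C\delta$. At $(\lambda,z+\delta W^\perp)$, the function of Proposition 7.1 is less than $m_\sigma(G)+\delta\hom(G,G)+\delta^2$. Perturb $\lambda$ into $\mathcal L^\circ$. ∎

## 8. Proof of Theorem 1.1

### 8.1. Test objects

Let $H$ be six times an ample class, and write $H^2=N^2=2g-2$ with $N>0$. Put
$$v_1=(1,0,1-g),\qquad v_2=(0,H,0),\qquad Z_0=v_1+iv_2=e^{iH}.$$
The classes $v_1,v_2$ are orthogonal and have square $N^2$.

Fix a smooth curve in $|H|$. Let $L$ denote a line bundle of degree $g-1$ on it with no sections. Let $\mathcal I$ denote the ideal sheaf of $g$ distinct points off the curve. Then $v(\mathcal I)=v_1$, $v(L)=v_2$, and $\operatorname{RHom}(\mathcal I,L)=0$.

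We have
$$u^2\ge-2\ \text{ and }\ |Z_0(u)|_1\le5\quad\Longrightarrow\quad u\in\mathbb Z(0,0,1). \tag{8.1}$$
Indeed, $Z_0(r,l,s)=r(g-1)-s+iH\cdot l$. Divisibility by six forces $H\cdot l=0$, so $l^2\le0$ and $rs\le1$. Since $g-1\ge36$, it follows that $r=0$. No $(-2)$-class in $NS(X)$ is orthogonal to $H$, so $l=0$.

In particular $Z_0\in\mathcal P_0$. Let $\sigma_0$ be Bridgeland's geometric stability condition with central charge $Z_0$.

**Lemma 8.1.** *Suppose $\sigma\in\Sigma$ has central charge $v_1\pm iv_2$, and that some $\mathcal I$ and some $L$ are $\sigma$-semistable. Then $\sigma$ is an even shift of $\sigma_0$.*

*Proof.* Apply Proposition 7.2 with $\mathcal C=0$. Take $G=\mathcal I\oplus L$ at its actual phases, and take $E$ to be a skyscraper sheaf $\mathcal O_q$. This gives
$$m_\sigma(\mathcal O_q)\le\hom(\mathcal I\oplus L,\mathcal O_q)\le5.$$
By (8.1), all factors of $\mathcal O_q$ have classes in $\mathbb Z(0,0,1)$. Each HN factor $B$ is therefore isotropic, so $\dim\operatorname{Ext}^1(B,B)\ge2$.

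Mukai's lemma [HMS1, Lemma 2.7] bounds the sum of these dimensions by $\dim\operatorname{Ext}^1(\mathcal O_q,\mathcal O_q)=2$. So $\mathcal O_q$ is semistable. Its class is primitive and its factors have classes that are multiples of it, so it is stable.

If all skyscrapers are stable, they have the same phase [FLZ, Proposition 2.9]. A stability condition over $\mathcal P_0$ with this property lies over $\mathcal P_0^+$, and is determined up to even shift by its central charge [Br2, §§10–11]. ∎

Choose infinite sequences of pairwise non-isomorphic sheaves $\mathcal I_j$ and $L_j$. Passing to subsequences, arrange that either all or none of the $\mathcal I_j$ are $\sigma_0$-semistable, and likewise for the $L_j$. Put
$$G=\frac1n\sum_{j=1}^n(\mathcal I_j+L_j).$$
There are no morphisms between distinct stable sheaves of the same class. Hence
$$\hom(G,G)=2N^2+8/n .$$

### 8.2. Tubes

Let $\Gamma(Z)$ be the Gram matrix of $x,y$. Write $Z=Z^++Z^-$, with $Z^+$ in the span of $v_1,v_2$ and $Z^-$ orthogonal to it. Then $\Gamma=\Gamma^+-\Gamma^-$ with $\Gamma^\pm\ge0$. Put
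$$\varrho=\operatorname{tr}\big((\Gamma^+)^{-1}\Gamma^-\big).$$

For small $\varrho_0$, the set $\{\varrho\le2\varrho_0\}$ lies in $\mathcal P_0$. The set $\{\varrho<\varrho_0\}$ is the product of $GL_2(\mathbb R)$ and a ball. Since $\Sigma$ is a covering over $\mathcal P_0$, each component of its preimage is the product of $\widetilde{GL}{}_2^+(\mathbb R)$ and a ball. We call these contractible sets *tubes*.

A tube is *good* if some $\mathcal I_j$ and some $L_j$ are semistable along its core $\{\varrho=0\}$. By Lemma 8.1 there is at most one good tube. Along its core, all the $\mathcal I_j$ and $L_j$ are semistable.

Regard charges as vectors in $\mathbb R^2$, and put $|u|_Z^2=Z(u)^T\Gamma^{-1}Z(u)$. Then $|u|_Z$ is the length of the projection of $u$ to the plane of $Z$. Let $\mu_\sigma(E)$ be the sum of $|v(A)|_Z$ over the factors $A$ of $E$.

**Lemma 8.2.** *If $\varrho_0$ is small, there is $\gamma>0$, independent of $n$, such that:*

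(a) *$|v_1|_Z+|v_2|_Z\ge2N+\gamma$ whenever $\varrho(Z)\ge\varrho_0$;*

(b) *$\mu_\sigma(G)\ge2N+\gamma$ whenever $\sigma$ is not in a good tube.*

*Proof.* We have $|v_j|_Z\ge N$, and
$$|v_1|_Z^2+|v_2|_Z^2=N^2\operatorname{tr}(\Gamma^{-1}\Gamma^+)\ge N^2(2+\varrho).$$
This gives (a), and gives (b) outside all tubes.

On the core of a tube that is not good, all the $\mathcal I_j$ or all the $L_j$ fail to be semistable. Such a sheaf has $\mu>N$. Otherwise its HN phases would be congruent modulo $2$, and its HN filtration would split by Serre duality.

Only finitely many collections of stable classes have total length at most $N+1$. So the excess $\mu-N$ has a uniform positive lower bound. By (S2) and (5.1), $\log\mu$ is uniformly Lipschitz near the cores. This gives (b) for small $\varrho_0$. ∎

Fix $n$ with $8/n<N\gamma$. Then
$$\hom(G,G)-\tfrac12(2N+\gamma)^2<-N\gamma . \tag{8.2}$$

### 8.3. The function to be decreased

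Put $\nu(Z)=(\det\Gamma(Z))^{-1/4}$, which is homogeneous of degree $-1$. For every $\sigma\in\Sigma$,
$$m_\sigma(G)\ge2\,|\det(Z(v_1),Z(v_2))|^{1/2}=2N(\det\Gamma^+)^{1/4}\ge2N/\nu(Z). \tag{8.3}$$

Let $\varphi:S^k\to\Sigma$ be continuous, with $k\ge0$. We will homotope $\varphi$ into a good tube. This proves the theorem, because a weakly contractible manifold is contractible.

Rescale so that $\nu=1$ on the image of $\varphi$, and choose $M>2\max m_\varphi(G)+1$. The set
$$\mathcal K=\{Z\in\mathcal P:\nu(Z)=1,\ |Z(v_1)|_1+|Z(v_2)|_1\le M\}$$
is compact, since $\Gamma^-\le\Gamma^+$. Fix $\eta>0$, small in terms of $\mathcal K$, $M$ and $\gamma$.

We modify $\nu$ so that, in small charts, it depends only on $z$. Let $\mathcal R$ be the finite set of roots $\alpha$ with $|Z(\alpha)|\le1$ for some $Z\in\mathcal K$. Let $U$ range over the negative definite subspaces spanned by subsets of $\mathcal R$, including $0$. Write $Z_U\in\mathcal P$ for the projection of $Z$ to $U^\perp_{\mathbb C}$. For constants $0=\epsilon_0<\epsilon_1\ll\epsilon_2\ll\cdots\ll1$, put
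$$\tilde\nu(Z)=\max_U\,(1+\epsilon_{\dim U})\,\nu(Z_U).$$
Then $\nu\le\tilde\nu\le2\nu$. Call $U$ *active* at $Z$ if it attains the maximum.

**Lemma 8.3.** *The $\epsilon_d$ can be chosen with the following properties. If $U$ is active at $p\in\mathcal K$, then every $u\in\Lambda\setminus U$ with $u^2\ge-2$ satisfies*
$$p(u)\ne0,\qquad|p_U(u)-p(u)|\le\eta|p(u)|.$$
*If $\varrho(p)\le2\varrho_0$, only $U=0$ is active at $p$.*

*Proof.* Uniformly on $\mathcal K$, the number $\nu(p)/\nu(p_U)-1$ is comparable to $|p-p_U|^2$. So an active $U$ of dimension $d$ has $|p-p_U|\le C\sqrt{\epsilon_d}$. This gives the last assertion. It also settles the case $u\notin\mathcal R$, because these classes satisfy a uniform bound $|u|\le C|p(u)|$.

Fix a large constant $A$. Suppose that $\alpha\in\mathcal R\setminus U$ has $|p(\alpha)|\le A\sqrt{\epsilon_d}$. Then $p$ is $O(A\sqrt{\epsilon_d})$ on $U'=U+\mathbb R\alpha$. There are finitely many such subspaces, so $U'$ is negative definite when $\epsilon_d$ is small. Moreover $|p-p_{U'}|^2\le CA^2\epsilon_d$.

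If $\epsilon_{d+1}\gg A^2\epsilon_d$, then $U'$ gives a larger value than $U$, a contradiction. Hence $|p(\alpha)|>A\sqrt{\epsilon_d}$. Taking $A\gg1/\eta$ finishes the proof. ∎

Put $F(\sigma)=m_\sigma(G)\,\tilde\nu(Z_\sigma)$. This function is scale invariant. By (8.3) it is at least $2N$, and $F\circ\varphi<M-1$. If $F(\sigma)\le M$ and $\nu(Z_\sigma)=1$, then $Z_\sigma\in\mathcal K$.

Choose $0<\kappa<N/M$ and a smooth function $\vartheta:\Sigma\to[\kappa,1]$ as follows. Outside a good tube, $\vartheta=1$. On a good tube it is a nondecreasing function of $\varrho$, equal to $\kappa$ for $\varrho\le\varrho_0/4$ and to $1$ for $\varrho\ge\varrho_0/2$.

Any point with $\vartheta F<2N$ lies in a good tube. So it suffices to homotope $\varphi$ into $\{\vartheta F<2N\}$.

From now on, use only balls centred at points $p\in\mathcal K$ that are small enough for the following to hold.

* Lemma 5.1 and Corollary 7.3 apply, and the ball lies in a fixed compact neighbourhood of $\mathcal K$.
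* Only subspaces active at $p$ can be active on the ball. For these subspaces, the inequality of Lemma 8.3 holds throughout the ball with $2\eta$ in place of $\eta$.
* If the ball meets $\{\varrho\le\varrho_0\}$, then $\varrho(p)\le2\varrho_0$.

A subspace active at $p$ contains every small root. Therefore, on each chart, both $\tilde\nu$ and $\vartheta\tilde\nu$ are maxima of finitely many smooth positive functions of $z$ alone.

### 8.4. Moving one point

**Lemma 8.4.** *There is $c>0$ with the following property. Fix one of these balls and a compact subset of it. Let $\sigma$ lie over that subset, with $\nu=1$ and $F\le M$. For all sufficiently small $\delta$, there is $\sigma'$ in the same chart such that*
$$|z'-z|\le C\delta,\qquad F(\sigma')\le F(\sigma),\qquad (\vartheta F)(\sigma')\le\max\{(1-c\delta)(\vartheta F)(\sigma),\ \kappa M\}.$$
*The constant $C$ and the allowed range of $\delta$ are independent of $\sigma$.*

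*Proof.* First suppose that $\sigma$ lies in a good tube. Replace $Z$ by $Z^++(1-\delta)Z^-$.

Along the segment from $Z^+$ to $Z$, the mass of $G$ is convex. It is bounded below by the constant $|Z(v_1)|_1+|Z(v_2)|_1$, which it attains at $Z^+$. So the mass does not increase under our move. Neither does $\vartheta$. The function $\tilde\nu=\nu$ does not increase, and it decreases at a definite rate when $\varrho\ge\varrho_0/4$. This proves the lemma in this case.

Otherwise, take $\sigma'$ from Corollary 7.3. Let $U$ be active at the centre of the ball, and put $m=m_\sigma(G)$. The derivative of $\log\nu(Z_U)$ in the direction $W^\perp$ is
$$-\frac12\sum_{u_i\notin U}r_i\,e_i^T\,\Gamma(Z_U)^{-1}Z_U(u_i)=-\frac12\sum_{u_i\notin U}r_i\frac{|u_i|^2_{Z_U}}{|Z(u_i)|_1}+O(\eta).$$
The equality uses Lemma 8.3, and the implied constant depends only on $\mathcal K$ and $M$. By Cauchy–Schwarz, the derivative is at most
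$$-\frac1{2m}\Big(\sum_ir_i|u_i|_{Z_U}\Big)^2+O(\eta).$$

If $U=0$, the sum is $\mu_\sigma(G)$, which is at least $2N+\gamma$ by Lemma 8.2(b). If $U\ne0$, then $Z_U$ is orthogonal to a root, so $\varrho(Z_U)\ge\varrho_0$. The triangle inequality and Lemma 8.2(a) give the same bound.

By Corollary 7.3 and (8.2), the change in $\log(m\,\nu(Z_U))$ is therefore at most
$$-\delta N\gamma/M+O(\eta)\,\delta+O(\delta^2).$$
For our small $\eta$, this gives $F(\sigma')\le(1-c\delta)F(\sigma)$. Finally, $\vartheta(\sigma')\le1=\vartheta(\sigma)$. ∎

### 8.5. Moving the sphere

Choose finite covers $\mathfrak B_k,\dots,\mathfrak B_0$ of $\mathcal K$ by such balls, in that order, together with numbers $\rho_j>0$. Require that the $2\rho_j$-neighbourhood of each point of $\mathcal K$ lies in a ball of $\mathfrak B_j$. Require also that the balls of $\mathfrak B_i$ have diameter $<\rho_j$ for $i<j$. These covers stay fixed, and we take $\delta$ small.

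Suppose that $\nu=1$ and $F\le M$ on the image of $\varphi$. Triangulate $S^k$ so finely that the central charges on each simplex have diameter $<\delta$.

For each $j$-simplex $\Delta$, choose a ball of $\mathfrak B_j$ containing the $\rho_j$-neighbourhood of those central charges. Let $Y_\Delta$ be the chart over it that contains $\varphi(\Delta)$. These charts increase with $\Delta$. The $z$-coordinate of a larger chart is a linear function of that of a smaller chart.

For each vertex $u$, apply Lemma 8.4 to $\varphi(u)$, obtaining $\sigma_u\in Y_u$. Let $\mathcal O_\Delta\subset Y_\Delta$ be the set of $\sigma$ for which $(z(\sigma),m_\sigma(G))$ lies in
$$\operatorname{conv}\{(z(\sigma_u),m_{\sigma_u}(G)):u\in\Delta\}+\{|\zeta|_\infty<\delta_j\}\times(-\infty,\delta^2).$$
Here $\delta_0\ll\cdots\ll\delta_k=\delta^2$, so that these sets also increase with $\Delta$.

The set $\mathcal O_\Delta$ is nonempty. It is cut out by the inequality defining the ball and by finitely many inequalities $a\,m_\sigma(G)+l(z)<0$, with $a\ge0$ and $l$ affine. By Proposition 7.1, Theorem 6.3 and Lemma 6.2, it is weakly contractible.

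Induction over skeleta therefore gives $\varphi':S^k\to\Sigma$ with $\varphi'(\Delta)\subset\mathcal O_\Delta$ for all $\Delta$. It is homotopic to $\varphi$, because both maps send each $\Delta$ into the contractible set $Y_\Delta$.

The points $z(\sigma_u)$, for $u\in\Delta$, are within $O(\delta)$ of each other. Let $f(z)$ be one of the smooth positive functions whose maximum is $\tilde\nu$ or $\vartheta\tilde\nu$ on $Y_\Delta$. At this scale, $1/f$ is affine up to an error $O(\delta^2)$. So a bound $m f\le A$ at the points $\sigma_u$ implies $mf\le A+C\delta^2$ on $\mathcal O_\Delta$. Consequently
$$\max F\circ\varphi'\le\max F\circ\varphi+C\delta^2,$$
$$\max(\vartheta F)\circ\varphi'\le\max\{(1-c\delta)\max(\vartheta F)\circ\varphi,\ \kappa M\}+C\delta^2 .$$
The constant $C$ is independent of $\varphi$ and $\delta$.

Rescale $\varphi'$ to have $\nu=1$, and repeat. Choose $T$ with $e^{-cT}M<N$, and perform $\lceil T/\delta\rceil$ steps. The accumulated error is $O(\delta)$. So for small $\delta$, the bound $F\le M$ persists, and at the end
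$$\vartheta F\le N+O(\delta)<2N .$$
The final map lies in the good tube, which is contractible. Thus every map $S^k\to\Sigma$, for every $k\ge0$, is null-homotopic. This proves Theorem 1.1. ∎
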